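\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\G}{\mathbb G}
\newcommand{\I}{\mathbb I}
\newcommand{\cC}{\mathcal C}
\newcommand{\dd}{\mathrm d}
\newcommand{\ee}{\mathrm e}
\newcommand{\st}{\mathrm{st}}
\newcommand{\dy}{\mathrm{dy}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\title{Charged loop ensembles, van der Waals tails\\ and the virial expansion of Coulomb matter}
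\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider point electrons and nuclei with Coulomb interaction, at fixed positive temperature and low density, in the thermodynamic limit. We prove that Debye screening breaks down: beyond the Debye length, and up to distances given by any power of the inverse density, the density correlations follow the $|y|^{-6}$ law predicted by Alastuey and Martin, with the amplitude computed by Cornu. We also prove that the pressure has a complete asymptotic expansion in half-integer powers and logarithms of the activity. Both results follow from a proof that a screened Mayer series for the \emph{Ginibre loop ensemble} is asymptotic to all orders. We assume neither charge symmetry nor a cutoff in the interaction.
\end{abstract}

\section{Introduction and main results}

\subsection{Overview}
This paper concerns the equilibrium state of a dilute plasma of quantum electrons and nuclei. In a weakly coupled \emph{classical} plasma, correlations decay exponentially on the scale of the Debye length \cite{BF,Imbrie}. Federbush suggested that this fails in quantum mechanics \cite{BF2}. A quantum particle is a random charged loop, and the plasma screens only the time average of its charge. The fluctuating dipoles that remain should produce a van der Waals tail \cite{AM,Cornu}. The formal graph series behind this prediction also gives an expansion of the pressure in half-integer powers and logarithms \cite{ACP,BY}. Our goal is to justify such a series, to all orders, for the true Coulomb Hamiltonian.

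Consider finitely many species $\alpha$ of bosons or fermions, with masses $m_\alpha>0$ and charges $e_\alpha\neq0$. Different spin states count as different species. We absorb the temperature and Planck's constant into the masses and charges. On the Fock space over the open ball $\Lambda\subset\R^3$ of radius $L$ centred at $0$, the Hamiltonian is
\begin{equation}
H=T+\sum_{i<j}\frac{e_ie_j}{|x_i-x_j|},\qquad T=-\sum_i\frac{\Delta_i}{2m_i},
\end{equation}
with Dirichlet boundary conditions. Let $N_\alpha$ be the number of particles of species $\alpha$, and $N=\sum_\alpha N_\alpha$. Given activities $z_\alpha>0$, we set $\zeta_\alpha=(2\pi/m_\alpha)^{3/2}z_\alpha$ and
\begin{equation}
\Xi=\tr\Bigl(\ee^{-H}\prod_\alpha\zeta_\alpha^{N_\alpha}\Bigr),\qquad
\langle A\rangle_L=\frac1\Xi\tr\Bigl(A\,\ee^{-H}\prod_\alpha\zeta_\alpha^{N_\alpha}\Bigr),\qquad
\kappa^2=4\pi\sum_\alpha z_\alpha e_\alpha^2 .
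\end{equation}
The \emph{Debye length} is $1/\kappa$.

We start from the approach of Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS} to lattice Bose gases. They treat the gas as a classical ensemble of Ginibre loops \cite{Ginibre}, and control it by a cluster expansion on loop space, uniformly in the volume and in a limit where the ensemble degenerates. At low density our loops shrink to points on the scale $1/\kappa$, as in their large-mass limit, and both of our theorems describe corrections to this collapse. However, our loop weights have signs, their absolute values are not stable, and the interaction is not integrable. We proceed in three steps.
\begin{itemize}
\item[(a)] We expand only the short-range part of the interaction into clusters of loops. Path-space estimates work when its coupling constant is imaginary, and stability of matter works when the coupling constant has real part $2$. The three-lines theorem then gives convergence at the physical value $1$ (Section \ref{sec:loops}).
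\item[(b)] We show that an external charge cannot lower the free energy by much, uniformly in $L$. To do so we optimize over the external charge, with a penalty. The potential of an optimizer solves an obstacle-type problem, and the maximum principle forces the optimizer to vanish (Section \ref{sec:external}). This takes the place of the positivity that is available under charge symmetry.
\item[(c)] With this bound we iterate an integration by parts formula around the screened potential, gaining a power of the activity at each step (Section \ref{sec:series}). The resulting graphs are analysed in Sections \ref{sec:tail} and \ref{sec:pressure}.
\end{itemize}

\subsection{Statement of the main results}
The following assumption is in force throughout.

\begin{assumption}\label{ass}
All negatively charged species are fermions. The activities are $z_\alpha=zn_\alpha$, where $z>0$ is small and the fixed numbers $n_\alpha>0$ satisfy $\sum_\alpha n_\alpha e_\alpha=0$.
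\end{assumption}

The last condition is the usual way to remove the redundancy in the chemical potentials caused by bulk neutrality \cite[Section I.D]{BM}.

Let $B$ be the ball of unit volume centred at $0$, and let $N_\alpha(B+y)$ count the particles of species $\alpha$ in $B+y$. Define
\begin{align}
\rho^{T,L}_{\alpha\beta}(y)&=\bigl\langle N_\alpha(B)N_\beta(B+y)\bigr\rangle_L-\bigl\langle N_\alpha(B)\bigr\rangle_L\bigl\langle N_\beta(B+y)\bigr\rangle_L,\\
\mathcal A_\alpha&=\frac{e_\alpha^2}{m_\alpha}-e_\alpha\,\frac{\sum_\beta n_\beta e_\beta^3/m_\beta}{\sum_\beta n_\beta e_\beta^2}.
\end{align}

\begin{theorem}[Van der Waals tail]\label{thm:tail}
For all $\varepsilon>0$ and $M\geq1$ there is a constant $C$ such that, for all small enough $z$ and all $y$ with $z^{-1/2-\varepsilon}\leq|y|\leq z^{-M}$,
\begin{equation}
\limsup_{L\to\infty}\,\biggl|\rho^{T,L}_{\alpha\beta}(y)-\frac{z_\alpha z_\beta\,\mathcal A_\alpha\mathcal A_\beta}{240\,|y|^6}\biggr|
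\leq\frac{z^2}{|y|^6}\Bigl(\kappa+\frac1{\kappa|y|}\Bigr)|\log z|^C .
\end{equation}
\end{theorem}

Since $e_\alpha/m_\alpha$ takes both signs, $\mathcal A_\alpha\neq0$ for at least two species. For the hydrogen plasma, $\mathcal A_\alpha=\frac12e^2(m_{\rm e}^{-1}+m_{\rm p}^{-1})$ for every $\alpha$. Choosing $|y|=z^{-2K-1}$ gives the following.

\begin{corollary}[Breakdown of Debye screening]\label{cor:debye}
Let $\mathcal A_\alpha\mathcal A_\beta\neq0$ and $K\geq1$. For all small enough $z$ there exists $y$ such that
\[
\liminf_{L\to\infty}|\rho^{T,L}_{\alpha\beta}(y)|>\exp\bigl(z^{-K}-z^K|y|\bigr).
\]
\end{corollary}

We turn to thermodynamics. Let $p(z)$ and $\rho(z)$ be any limit points of $|\Lambda|^{-1}\log\Xi$ and $|\Lambda|^{-1}\langle N\rangle_L$ as $L\to\infty$. (For the existence of the limiting pressure see \cite{LL}; we do not need it.)

\begin{theorem}[Complete low-density expansion]\label{thm:pressure}
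There are polynomials $P_4,P_5,\dots$ such that, for every integer $K\geq4$, as $z\to0$,
\begin{equation}\label{eq:pexp}
p(z)=\sum_\alpha z_\alpha+\frac{\kappa^3}{12\pi}+\sum_{k=4}^Kz^{k/2}P_k(\log z)+o(z^{K/2}).
\end{equation}
The density $\rho(z)$ has the expansion obtained by applying $z\partial_z$ term by term. Each $P_k$ is determined by finitely many of the Mayer graphs in Corollary \ref{cor:graphs} below.
\end{theorem}

\begin{remark}
Eliminating $z$ gives the virial equation of state $p=\rho-\kappa^3/(24\pi)+\cdots$ to all orders in $\rho^{1/2}$ and $\log\rho$. We do not evaluate $P_4,P_5,\dots$ in closed form.
\end{remark}

\begin{remark}
The volume is infinite in Theorem \ref{thm:tail}, but the threshold for $z$ depends on $M$. We do not control $|y|\to\infty$ at fixed $z$. Thus Corollary \ref{cor:debye} excludes screening with uniform constants on the Debye scale, and on every polynomial scale. It does not exclude an exponential decay that sets in only beyond all powers of $1/z$. That stronger form of the problem is not solved here.
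\end{remark}

\subsection{Related results}
The review \cite{BM} describes both problems, and lists a proof of the absence of exponential screening among its open questions. The tail was predicted by Alastuey and Martin \cite{AM}. Its low-density amplitude is due to Cornu \cite{Cornu} and was rederived in \cite{BY}. The cancellation of single dipole lines by rotation invariance, which we use in Section \ref{sec:tail}, comes from these formal analyses. Absence of screening has been proved for time-displaced correlations in a lattice model \cite{BS}, for two quantum charges in a classical plasma \cite{AM}, and in an approximation to the quantum gas \cite{BK}.

The pressure was computed formally to order $\rho^2$ by Ebeling \cite{Ebeling} and to order $\rho^{5/2}$ by Alastuey and Perez \cite{AP}; see \cite{ACP,BY} for the structure of higher orders and \cite{RLER} for recent numerical tests. Rigorous results identify the leading ideal-gas behaviour, at fixed temperature \cite{LP} and in the atomic and molecular limits \cite{Fefferman,CLY2,GS}. We know of no earlier proof of the tail, or of an expansion to all orders, for point electrons and nuclei.

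Under charge symmetry, bounds like the one in step (b) follow from the sine-Gordon transformation \cite{FP}. Kennedy \cite{Kennedy} used such bounds to justify classical Debye--H\"uckel theory. For recent work on the planar classical one-component plasma see \cite{BL}. Combining a priori bounds with integration by parts is a well-known way to show that a series is asymptotic \cite{BFLLS}. Our bookkeeping of the screening mass is that of screened perturbation theory \cite{KPP}.

\section{The Ginibre representation and the cluster expansion}\label{sec:loops}

\subsection{Notation}
Constants $C$ may depend on the data in Assumption \ref{ass} and on parameters that we call fixed, but never on $z$ or $L$. We always take $z$ small, and we set
\[
\eta=z^{1/10},\qquad R=\eta^{-2},\qquad \ell=\log(1/z).
\]
Thus $\kappa$ is a constant multiple of $\eta^5$. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\leq\ell^CY$. A quantity is \emph{negligible} if it is $O(z^K)$ for every $K$.

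Let $Y_a(x)=\ee^{-a|x|}/|x|$ and $v=Y_0$. Fix a smooth radial probability density $\chi$ supported in $\{|x|\leq1/2\}$, and put $\chi_R=R^{-3}\chi(\cdot/R)$ and $g^R=\chi_R*g$. Uniformly in $a\geq0$,
\begin{equation}\label{eq:newton}
\|Y_a-Y_a*\chi_R\|_{L^1}\leq CR^2 .
\end{equation}
For $a=0$ this follows from Newton's theorem. For $a>0$, convolve with $\delta-a^2Y_a/4\pi$, which has total variation $2$.

A \emph{source} is a continuous map $g$ from $\R/\mathbb Z$ to the complex space $L^1\cap L^2(\R^3)$. It is \emph{static} if it does not depend on the time $\tau$. We write $\bar g=\int_0^1g(\tau)\,\dd\tau$, $g^\circ=g-\bar g$, $\|g\|_p=\sup_\tau\|g(\tau)\|_{L^p}$, and
\[
\|g\|=\eta\|g\|_1+\|g\|_{6/5}+\|g\|_2,\qquad
\ip gh=\int_0^1\dd\tau\int\dd x\,gh,\qquad D(g)=\tfrac12\ip g{v*g}.
\]
The pairing is bilinear, and convolutions act on $x$. The Hardy--Littlewood--Sobolev inequality gives $|\ip g{Y_a*h}|\leq C\|g\|\|h\|$ for $\re a\geq0$. The derivative in the direction of a source $\gamma$ is $\partial_\gamma$.

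\subsection{The Ginibre representation}
Let $u=v-\chi*v*\chi$ and $U=\sum_{i<j}e_ie_ju(x_i-x_j)$. Then $0\leq u\leq v$, and $u(x)=0$ for $|x|\geq1$. We have
\begin{equation}\label{eq:split}
H=T+U+D\Bigl(\sum_ie_i\chi(\cdot-x_i)\Bigr)-D(\chi)\sum_ie_i^2 .
\end{equation}
The three lemmas of this section are of a standard kind and are proved in Appendix \ref{app:aux}.

\begin{lemma}[Stability]\label{lem:stab}
For small enough $\zeta>0$, all $s\in[0,2]$ and all bounded open $\Omega\subset\R^3$, the trace over the Fock space of $\Omega$ satisfies $\tr_\Omega(\zeta^N\ee^{-T-sU})\leq\ee^{C\zeta|\Omega|}$.
\end{lemma}

\begin{lemma}[H\"older's inequality]\label{lem:holder}
Consider a fixed number of particles of each of finitely many kinds, each kind confined to a bounded open set. Let $V(\tau)$ be a complex linear combination of the functions $u(x_i-x_j)$ with constant coefficients, plus a bounded, uniformly continuous complex function of $\tau\in\R/\mathbb Z$ and the positions. Let $A$ be a bounded function of the positions. Suppose that $A$ and $V$ are symmetric in identical particles. Then the trace of the time-ordered exponential of $-\int_0^1(T+V(\tau))\,\dd\tau$, defined by the Feynman--Kac formula and with $A$ inserted at any one time, has modulus at most
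\[
\|A\|_\infty\exp\int_0^1\log\tr\ee^{-T-\re V(\tau)}\,\dd\tau .
\]
\end{lemma}

A \emph{loop} $\omega$ consists of a species $\alpha$ and a closed path of integer duration $k=|\omega|\geq1$. Let $\mathbb W^{\alpha,k}_x$ be the unnormalized Brownian bridge measure from $x$ to $x$ with generator $\Delta/2m_\alpha$. With $\varsigma_\alpha=1$ for bosons and $\varsigma_\alpha=-1$ for fermions, the single-loop measure is
\[
\mathbb L=\sum_\alpha\sum_{k\geq1}\frac{\varsigma_\alpha^{k-1}}k\bigl(\zeta_\alpha\ee^{e_\alpha^2D(\chi)}\bigr)^k\int\dd x\,\mathbb W_x^{\alpha,k}.
\]
A \emph{configuration} $c$ is a finite unordered collection of loops, of total duration $|c|$. Cutting the loops at integer times gives $|c|$ particle paths $x_i(\tau)$, $\tau\in[0,1]$. Let $U(c)$ be the time integral of $U$ along these paths, and define the real source
\[
q_c(\tau,x)=\sum_ie_i\chi(x-x_i(\tau)),\qquad \|q_c\|\leq C|c| .
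\]
We write $x(c)$ for the average of the points $x_i(0)$, and $d(c)$ for one plus the diameter of the union of the paths. We tile $\R^3$ by closed unit cubes, and let $X(c)$ be the set of cubes met by the paths.

Let $\G=\ee^{-U}\sum_{n\geq0}\mathbb L^{\otimes n}/n!$, regarded as a measure on configurations. A subscript $\Lambda$ restricts a measure to configurations inside $\Lambda$. Integrals are always taken at fixed $|c|$ first and then summed over $|c|$. For a source $g$ define
\[
\Xi_N(g)=\int_{|c|=N}\G_\Lambda(\dd c)\,\ee^{-D(q_c+g)},\qquad \Xi(g)=\sum_{N\geq0}\Xi_N(g).
\]
By \eqref{eq:split} and Ginibre's formula (see \cite{Ginibre}, \cite[Section V.A]{BM} and \cite{FKSS}), we have $\Xi(0)=\Xi$. More generally, for real static $f$, $\Xi(f)$ is the partition function in the presence of the external charge $f$, including its self-energy. Since $D\geq0$ on real charges, the min-max principle and Lemma \ref{lem:stab} give
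\begin{equation}\label{eq:crude}
0\leq\Xi_N(f)\leq\G_\Lambda(|c|=N),\qquad\sum_N\G_\Lambda(|c|=N)\leq\ee^{Cz|\Lambda|}.
\end{equation}
Moreover, $\re D(q_c+g)=D(q_c+\re g)-D(\im g)$. Lemma \ref{lem:holder}, together with H\"older's inequality for the sum over particle numbers, therefore yields
\begin{equation}\label{eq:holder}
|F(g)|\leq\ee^{D(\im g)}\sup_\tau F(\re g(\tau))\qquad\text{for $F=\Xi$ or $F=\Xi_N$}.
\end{equation}
In particular, $\Xi$ is an entire function of $g$.

\subsection{The cluster expansion}
Let $U(\omega,\omega')$ be the mutual energy of two loops. The \emph{cluster measure} is
\[
\M=\sum_{n\geq1}\frac1{n!}\prod_{i=1}^n\ee^{-U(\omega_i)}\mathbb L(\dd\omega_i)\sum_G\prod_{\{i,j\}\in G}\bigl(\ee^{-U(\omega_i,\omega_j)}-1\bigr),
\]
where $G$ runs over connected graphs on $\{1,\dots,n\}$. Let $\star$ denote convolution with respect to the union of configurations. Then $\G_\Lambda=\exp_\star\M_\Lambda$, which is a finite identity at each value of $|c|$. The measure $\M$ is invariant under Euclidean isometries, and its part with $|c|=N$ is proportional to $z^N$. We call a cluster with $|c|=1$ a \emph{monomer}. On monomers,
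\begin{equation}\label{eq:monomer}
\ee^{-D(q_c)}\,\M(\dd c)=\sum_\alpha z_\alpha\int\dd x\,\mathbb P_x^\alpha(\dd c),
\end{equation}
where $\mathbb P^\alpha_x$ is the normalized bridge measure of duration one.

\begin{lemma}[Brownian estimates]\label{lem:brown}
For fixed $b$ and $N$, uniformly in $k\geq1$ and $s\geq0$,
\begin{gather}
\int\mathbb W_x^{\alpha,k}(\dd\omega)\,\ee^{b|X(\omega)|}\leq C^k,\label{eq:sausage}\\
|\M|\bigl(|c|=N,\ x(c)\in B,\ d(c)\geq s\bigr)\leq Cz^N\ee^{-s^2/C}.\label{eq:gauss}
\end{gather}
\end{lemma}

The bound \eqref{eq:gauss} gives no control of large $N$, for which we need cancellations. By a \emph{local observable} we mean a function $A(c)$ of the species and positions at one time, such that $|A(c)|\leq C\ee^{|c|}$, and $A(c)=0$ unless some particle is in a given ball of radius one. Examples are $q_c(\tau,x)$, the numbers $N_\alpha(B+y)$ at time zero, and products of two such numbers.

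\begin{proposition}[Cluster bound]\label{prop:cluster}
Let $F$ be $\Xi$ or one of the functions $\Xi_n$. Let $f$ be real and static, and suppose that
\begin{equation}\label{eq:hyp}
F(f+f')\leq K\ee^{2\|f'\|}\qquad\text{for all real static $f'$}.
\end{equation}
For a source $g$ put $K_g=K\ee^{2\|g\|+D(\im g)}$. Then $|F(f+g)|\leq K_g$, and for local observables $A,A'$ at the same time,
\begin{align}
\Bigl|\int_{|c|=N}\M_\Lambda(\dd c)\,A(c)F(f+g+q_c)\Bigr|&\leq K_g(Cz)^N,\label{eq:cl1}\\
\Bigl|\int_{|c|=N}\int_{|c'|=N'}\M_\Lambda(\dd c)\M_\Lambda(\dd c')\,A(c)A'(c')F(f+g+q_c+q_{c'})\Bigr|&\leq K_g(Cz)^{N+N'}.\label{eq:cl2}
\end{align}
The constant $C$ does not depend on $F,f,g,K,N,N'$.
\end{proposition}

\begin{proof}
By \eqref{eq:holder} and \eqref{eq:hyp}, for every $c$, including the empty one,
\begin{equation}\label{eq:Fq}
|F(f+g+q_c)|\leq K_g\ee^{C|c|}.
\end{equation}
A \emph{polymer} is a nonempty finite set of cubes with connected union. Two polymers are compatible if their unions are disjoint, and hence at distance at least one. Let $w_X$ be the restriction of $\G_\Lambda$ to $\{X(c)=X\}$. Since $u$ has range one, $\G_\Lambda$ is the sum of $w_{X_1}\star\dots\star w_{X_k}$ over all sets of pairwise compatible polymers. Taking the logarithm, we get
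\[
\M_\Lambda=\sum_{k\geq1}\sum_{X_1,\dots,X_k}\varphi(X_1,\dots,X_k)\,w_{X_1}\star\dots\star w_{X_k},
\]
where $\varphi$ is the Ursell function of the polymer gas. By \cite{KP}, there is an absolute constant $b$ such that the sum of $|\varphi|\prod_i\ee^{-b|X_i|}$, over all $k$ and all tuples whose union contains a given cube, is at most one. As $A$ is local, \eqref{eq:cl1} follows if we find a constant $z_0>0$ such that
\begin{equation}\label{eq:polymer}
\Bigl|\int_{|c|=N}(w_{X_1}\star\dots\star w_{X_k})(\dd c)\,A(c)F(f+g+q_c)\Bigr|\leq CK_g\Bigl(\frac z{z_0}\Bigr)^N\prod_i\ee^{-b|X_i|}.
\end{equation}
In the measures $w_{X_i}$, but not in $F$, replace $z$ by $z_0$ and $U$ by $sU$. Call the resulting integral $I(s)$. It is analytic and bounded on the strip $0\leq\re s\leq2$, and the left-hand side of \eqref{eq:polymer} is $(z/z_0)^N|I(1)|$.

Let $\re s=0$, so that $|\ee^{-sU}|=1$. Put $b'=2b+3$. Using $|X(c)|\leq\sum_{\omega\in c}|X(\omega)|$ and \eqref{eq:sausage}, we find for small $z_0$ that
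\[
\int|w_X|(\dd c)\,\ee^{C|c|}\leq\ee^{-b'|X|}\exp\int_{X(\omega)\subset X}|\mathbb L|(\dd\omega)\,\ee^{C|\omega|+b'|X(\omega)|}\leq\ee^{-(b'-1)|X|}.
\]
With \eqref{eq:Fq} this gives $|I(s)|\leq CK_g\prod_i\ee^{-(2b+2)|X_i|}$.

Let $\re s=2$. Write $\mathbf 1_{X(c)=X}=\sum_{Z\subset X}(-1)^{|X\setminus Z|}\mathbf 1_{X(c)\subset Z}$. The condition $X(c)\subset Z$ confines the paths to the open set $\Omega_Z=\Lambda\setminus\bigcup_{Q\notin Z}Q$. Hence $I(s)$ is a signed sum of $\prod_i2^{|X_i|}$ time-ordered traces. Each describes the original system together with $k$ auxiliary systems in $\Omega_{Z_1},\dots,\Omega_{Z_k}$. The auxiliary systems have Hamiltonians $T+sU$ and $N$ particles in total, and different systems are coupled only through $D$.

Lemma \ref{lem:holder} replaces $s$ by $2$ and $g$ by a static $\re g(\tau)$, at the cost of a factor $C\ee^{N+D(\im g)}$. We then use the Golden--Thompson inequality to separate the auxiliary Hamiltonians from the rest. The rest commutes with the auxiliary positions. The partial trace of its exponential over the original system is thus multiplication by $F(f+\re g(\tau)+q)$, where $q$ is the smeared auxiliary charge. By \eqref{eq:hyp} this is at most $K\ee^{2\|g\|+CN}$. By Lemma \ref{lem:stab}, each trace is therefore bounded by
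\[
CK_g\prod_i\tr_{\Omega_{Z_i}}\bigl((Cz_0)^N\ee^{-T-2U}\bigr)\leq CK_g\prod_i\ee^{|X_i|}
\]
for small $z_0$. Hence $|I(s)|\leq CK_g\prod_i\ee^{2|X_i|}$.

The three-lines theorem now gives \eqref{eq:polymer}. For \eqref{eq:cl2}, expand both measures and apply the same argument to the two tuples of polymers together.
\end{proof}

If $A$ is additive under unions of configurations, then $\G_\Lambda=\exp_\star\M_\Lambda$ implies $A\G_\Lambda=(A\M_\Lambda)\star\G_\Lambda$. For additive local observables $A,A'$ at the same time we deduce
\begin{align}
\int\G_\Lambda(\dd c)\,A\,\ee^{-D(q_c+g)}&=\int\M_\Lambda(\dd c)\,A(c)\,\Xi(g+q_c),\label{eq:one}\\
\int\G_\Lambda(\dd c)\,AA'\ee^{-D(q_c)}&=\int\M_\Lambda(\dd c)\,AA'\,\Xi(q_c)+\iint\M_\Lambda(\dd c)\M_\Lambda(\dd c')\,A(c)A'(c')\,\Xi(q_c+q_{c'}).\label{eq:two}
\end{align}
The sums over particle numbers may be rearranged here, by Proposition \ref{prop:cluster} with $F=\Xi_n$ and $K=\G_\Lambda(|c|=n)$, and by \eqref{eq:crude}. Taking $A=q_c(\tau,x)$ in \eqref{eq:one} gives the integration by parts formula
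\begin{equation}\label{eq:ibp}
\partial_\gamma\Xi(g)=-\ip{v*\gamma}g\,\Xi(g)-\int\M_\Lambda(\dd c)\,\ip{v*\gamma}{q_c}\,\Xi(g+q_c).
\end{equation}

\section{The free energy of an external charge}\label{sec:external}

In this section we verify \eqref{eq:hyp} for the physical system.

\begin{proposition}[A priori bound]\label{prop:apriori}
If $z$ is small and $L\geq L_0(z)$, then $\Xi(f)\leq\Xi(0)\,\ee^{2\|f\|}$ for all real static $f$.
\end{proposition}

The proof uses a linearized Boltzmann law. For real static $f$, define the mean charge and the mean potential by
\[
\varrho(x)=\frac1{\Xi(f)}\int\G_\Lambda(\dd c)\,q_c(\tau,x)\,\ee^{-D(q_c+f)},\qquad\psi=v*(f+\varrho).
\]
By cyclicity of the trace, $\varrho$ does not depend on $\tau$. It is continuous and vanishes for $|x|\geq L+1$. The function $\psi$ is continuous and tends to zero at infinity, and $\partial_\gamma\log\Xi(f)=-\ip\psi\gamma$.

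\begin{lemma}\label{lem:boltz}
Suppose that \eqref{eq:hyp} holds with $F=\Xi$ and $K=\Xi(f)$. Then $|\varrho|\leq C_0z$, where $C_0$ does not depend on $f$. If in addition $|f|\leq Cz$ and $|\psi|\leq3\eta$ everywhere, then
\begin{equation}\label{eq:boltz}
\varrho(x)=-\frac{\kappa^2}{4\pi}\psi(x)+O(z\eta^2)\qquad\text{for }|x|\leq L-\ell .
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:one} and \eqref{eq:cl1}. These also show that clusters with $|c|\geq2$ contribute $O(z^2)$ to $\varrho$. Put $\Phi(g)=\ee^{D(g)}\Xi(f+g)/\Xi(f)$, which is $O(1)$ for $\|g\|\leq C$. By \eqref{eq:monomer} and \eqref{eq:gauss}, for $|x|\leq L-\ell$,
\begin{equation}\label{eq:rhomono}
\varrho(x)=\sum_\alpha z_\alpha e_\alpha\int\dd x'\,\chi(x-x')\int\mathbb P^\alpha_{x'}(\dd c)\,\Phi(q_c)+O(z^2).
\end{equation}
By \eqref{eq:ibp}, \eqref{eq:cl1} and the bound on $f$, we have $|\partial_\gamma\Phi(g)|\leq Cz\|v*\gamma\|_1$ for $\|g\|\leq C$. Hence \eqref{eq:newton} gives $\Phi(q_c)=\Phi(q_c^R)+O(zR^2)$. Since $\|q_c^R\|\leq C\eta$, Cauchy's estimate for $s\mapsto\Phi(sq_c^R)$ on $|s|\leq1/\eta$ gives
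\[
\Phi(q_c^R)=1-\ip\psi{q_c^R}+O(\eta^2).
\]
Finally, $|\Delta\psi|\leq Cz$ and $|\psi|\leq3\eta$ imply $|\nabla\psi|\leq C\sqrt{\eta z}$, by the interior gradient estimate on balls of radius $\sqrt{\eta/z}$. As $zR^2$ and $R\sqrt{\eta z}$ are smaller than $\eta^2$, we conclude that $\Phi(q_c)=1-e_\alpha\psi(x)+O(\eta^2d(c))$ in \eqref{eq:rhomono}. Now use $\sum_\alpha z_\alpha e_\alpha=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:apriori}]
We first build a barrier to handle the wall. For large $L$ there is a continuous radial function $\sigma$, supported in a spherical shell of width $C\ell\eta^{-2}$, such that $\int\sigma=0$ and
\[
-z\eta^2\leq\sigma\leq C_0z,\qquad\sigma=C_0z\ \text{ for }L-\ell\leq|x|\leq L+1,\qquad\sigma\geq0\ \text{ for }|x|\geq L .
\]
By Newton's theorem, $\nabla v*\sigma$ vanishes off the shell and is $O(z\ell)$ on it. Hence $|v*\sigma|\leq Cz\ell^2\eta^{-2}\leq\eta/2$, and the function $a=\frac32\eta+v*\sigma$ takes values in $[\eta,2\eta]$. Define the norm
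\[
\mathcal N(f)=\int a|f|+z\|f\|_2\leq2\|f\| .
\]
It suffices to show that $f=0$ maximizes $\log\Xi(f)-\mathcal N(f)$ over real static $f$.

A maximizer exists. Indeed, by \eqref{eq:crude} a maximizing sequence $f_k$ is bounded in $L^1\cap L^2$, so we may assume that it converges weakly in $L^{6/5}$ and in $L^2$. The potentials $\chi*v*f_k$ then converge uniformly on $\Lambda$, while $D$ and $\mathcal N$ are lower semicontinuous. Thus each $\Xi_N$ is upper semicontinuous along the sequence, and so is $\Xi$ by \eqref{eq:crude}.

Suppose that a maximizer $f$ is nonzero. By the triangle inequality, $\Xi(f+f')\leq\Xi(f)\ee^{\mathcal N(f')}$. Hence Lemma \ref{lem:boltz} applies, and $|\varrho|\leq C_0z$. The Euler--Lagrange condition states that $-\psi=a\sgn f+zf/\|f\|_2$ where $f\neq0$, and $|\psi|\leq a$ elsewhere. Equivalently,
\begin{equation}\label{eq:EL}
f=-\frac{\|f\|_2}z\,(\sgn\psi)\,(|\psi|-a)_+ .
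\end{equation}
In particular $f$ is continuous, and $|\psi|-a$ attains a positive maximum at a point $x_0$ where $|f|$ is also maximal. Let $s=\sgn\psi(x_0)$. The function $s\psi-a$ has a maximum at $x_0$, and its distributional Laplacian is the continuous function $-4\pi(sf+s\varrho-\sigma)$. This cannot be positive at $x_0$. Since $sf(x_0)=-\|f\|_\infty$, we get
\begin{equation}\label{eq:max}
s\varrho(x_0)-\sigma(x_0)\geq\|f\|_\infty>0 .
\end{equation}
By the choice of $\sigma$, this forces $|x_0|\leq L-\ell$. It also gives $|f|\leq Cz$, and therefore $|\Delta\psi|\leq Cz$. By \eqref{eq:EL}, the $L^2$ norm of $(|\psi|-a)_+$ equals $z$. Comparing $\psi$ with its averages over unit balls, we obtain $|\psi|\leq2\eta+Cz\leq3\eta$. We may thus use \eqref{eq:boltz}. Since $s\psi(x_0)>\eta$,
\[
s\varrho(x_0)\leq-\frac{\kappa^2\eta}{4\pi}+Cz\eta^2<-z\eta^2\leq\sigma(x_0).
\]
This contradicts \eqref{eq:max}.
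\end{proof}

\section{The infinite-volume limit and the screened Mayer series}\label{sec:series}

Here we compute $\Xi(g)/\Xi(0)$ in the bulk to any order in $z$. Take a sequence $L\to\infty$, and move the origin to points $y_L$ with $L-|y_L|\to\infty$. By Propositions \ref{prop:cluster} and \ref{prop:apriori}, the entire functions $\Xi(g)/\Xi(0)$ are bounded by $\ee^{2\|g\|+C\|g\|^2}$. The space of sources is separable, so a subsequence converges pointwise, together with directional derivatives. We call the limit $W$ a \emph{bulk limit}. It obeys the same bound, and $W(0)=1$.

\subsection{The series}
Fix an integer $J\geq3$, and let $\mu=\kappa^J$. Let $\M'$ be the restriction of $\M$ to clusters with $|c|\leq2J$ and $d(c)\leq\ell$. For complex $\lambda$ with $\re\lambda>0$ and $|\lambda^2/\kappa^2-1|\leq1/2$, define
\[
\cC_\lambda g=Y_\lambda*\bar g+Y_\mu*g^\circ,\qquad b(c,c')=\ip{q_c}{\cC_\lambda q_{c'}},\qquad\M_\lambda(\dd c)=\ee^{-b(c,c)/2}\,\M'(\dd c).
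\]
Only the static part of a charge is screened on the Debye scale. The tiny mass $\mu$ makes all graphs converge absolutely; it is not present in the model. The Mayer series with a source $g$ is the formal power series in $t$ given by
\begin{equation}\label{eq:mayer}
\mathcal W_\lambda(g)=\ee^{-\ip g{\cC_\lambda g}/2}\sum_{n\geq0}\frac{t^n}{n!}\sum_G\int\prod_{i=1}^n\M_\lambda(\dd c_i)\prod_{\{i,j\}\in G}\bigl(\ee^{-b(c_i,c_j)}-1\bigr),
\end{equation}
where $G$ runs over connected graphs on $\{0,\dots,n\}$, and $q_{c_0}$ stands for $g$.

Given a formal series in $t$ with coefficients analytic in $\lambda$, we substitute $\lambda=\kappa\sqrt{1-t}$ and expand in $t$ again. We write $\mathcal R_J$ for the sum of the resulting coefficients of $t^0,\dots,t^{J-1}$. By Cauchy's estimate, a bound on the first $J$ original coefficients that is uniform in $\lambda$ carries over to $\mathcal R_J$. For the series \eqref{eq:mayer}, let $W_j(g)$ be the resulting coefficient of $t^j$.

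To measure the dipole moment of a source, we set
\[
[g]=\|g\|_1+\sup_\tau\inf\bigl\{\|p\|_{L^1}:g^\circ(\tau)=\nabla\cdot p\bigr\},\qquad\|g\|_*=\|g\|+\eta[g].
\]
We have $q_c^\circ=\nabla\cdot p_c$, where
\begin{equation}\label{eq:pc}
p_c(\tau,x)=-\sum_ie_i\int_0^1\dd\tau'\int_0^1\dd s\,\bigl(x_i(\tau)-x_i(\tau')\bigr)\,\chi\bigl(x-sx_i(\tau)-(1-s)x_i(\tau')\bigr).
\end{equation}
Hence the clusters of $\M'$ satisfy $[q_c]\prec1$, $\|q_c\|_*\leq C$ and $\|q_c^R\|_*\prec\eta$.

\begin{proposition}[The screened series is asymptotic]\label{prop:series}
Let $W$ be a bulk limit. For every fixed $r$, uniformly in $\|g\|_*\leq r$,
\[
W(g)-\sum_{i<j}W_i(g)\prec\eta^j\qquad(0\leq j\leq J).
\]
\end{proposition}

Before the proof, we record the consequence that we need. For $k\in\{1,2\}$ and local observables $A_i$, define
\begin{equation}\label{eq:Gamma}
\Gamma_\lambda(A_1,\dots,A_k)=\sum_{n\geq0}\frac{t^n}{n!}\sum_G\int\prod_{i=1}^{k+n}\M_\lambda(\dd c_i)\prod_{i=1}^kA_i(c_i)\prod_{\{i,j\}\in G}\bigl(\ee^{-b(c_i,c_j)}-1\bigr),
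\end{equation}
where $G$ runs over connected graphs on $\{1,\dots,k+n\}$. The first $k$ vertices are the \emph{roots}, and the others are \emph{free}.

\begin{corollary}\label{cor:graphs}
Uniformly in $|y|\geq1/\kappa$, we have
\begin{align*}
\limsup_{L\to\infty}\sup_{|x|\leq L-\sqrt L}\bigl|\langle N_\alpha(B+x)\rangle_L-\mathcal R_J\Gamma_\lambda(N_\alpha(B))\bigr|&\prec\eta^J,\\
\limsup_{L\to\infty}\bigl|\rho^{T,L}_{\alpha\beta}(y)-\mathcal R_J\Gamma_\lambda\bigl(N_\alpha(B),N_\beta(B+y)\bigr)\bigr|&\prec\eta^J.
\end{align*}
\end{corollary}

\begin{proof}
Divide \eqref{eq:one}, with $g=0$, and \eqref{eq:two} by $\Xi(0)$. By Propositions \ref{prop:cluster} and \ref{prop:apriori} and by \eqref{eq:gauss}, we may replace $\M_\Lambda$ by $\M'$ with an error $O(z^{2J})$. The first term on the right of \eqref{eq:two} then vanishes, because no cluster meets both balls. Pass to a bulk limit and apply Proposition \ref{prop:series}. That proposition also gives $W_j\prec\eta^j$ for $j<J$, so products may be truncated at total order $J$. Finally, $\mathcal W_\lambda(q_c+q_{c'})-\mathcal W_\lambda(q_c)\mathcal W_\lambda(q_{c'})$ is the usual sum over connected graphs with two roots.
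\end{proof}

\subsection{Proof of Proposition \ref{prop:series}}
Let $\I$ be the right-hand side of \eqref{eq:monomer}, with each bridge conditioned on $d(c)\leq\ell$. Since $Y_\lambda-v=-\lambda+O(\kappa^2|x|)$ and $|Y_\mu-v|\leq\mu$, on monomers of species $\alpha$ we have
\begin{equation}\label{eq:dress}
\M_\lambda=\bigl(1+e_\alpha^2\lambda/2+O_\prec(\kappa^2)\bigr)\,\I .
\end{equation}
The measure $\I$ is invariant under translations of space and rotations of time. Together with $\sum_\alpha z_\alpha e_\alpha=0$, this gives, for every source $h$,
\begin{equation}\label{eq:ideal}
\int\I(\dd c)\,\ip h{q_c}=0,\qquad\int\I(\dd c)\,\ip{\bar h}{q_c}\,q_c=\frac{\kappa^2}{4\pi}\,\varpi*\bar h .
\end{equation}
Here $\varpi$ is a radial probability density supported in $\{|x|\leq\ell\}$, which does not depend on $\tau$.

Write $\cC=\cC_\kappa$. For an entire function $F$, a source $\gamma$ and $h=\cC\gamma$, define
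\begin{equation}\label{eq:B}
\mathcal B_\gamma F(g)=\frac{\kappa^2}{4\pi}\,\partial_{\bar h}F_g(0)-\int\M_\kappa(\dd c)\,\ip h{q_c}F_g(q_c),\qquad F_g(q)=\ee^{-\ip g{\cC q}}F(g+q).
\end{equation}
We use two families of seminorms,
\[
S_r(F)=\sup_{\|g\|_*\leq r}|F(g)|,\qquad S_r'(F)=\sup_{\|g\|_*\leq r}\sup_c|\partial_{q_c-q_c^R}F(g)|,
\]
where $c$ runs over the monomers of $\M'$.

\begin{lemma}\label{lem:gain}
For every fixed $r$ there is a fixed $r'$ such that, with $S=S_{r'}(F)$ and $S'=S'_{r'}(F)$, the following holds.
\begin{itemize}
\item[(i)] $S_r(\mathcal B_\gamma F)\prec[\gamma]\,(\eta^2S+S')$ for every $\gamma$.
\item[(ii)] $S_r(\mathcal B_\gamma F)\prec\eta^6S$ if $\gamma=q_c-q_c^R$ for a monomer $c$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\|g\|_*\leq r$. For $r'$ large we have $|F_g(q)|\leq CS$ when $\|q\|_*\leq C$. Hence $|\partial_qF_g(0)|\leq CS\|q\|_*$ for all $q$.

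In case (ii), \eqref{eq:newton} gives $\|h\|_1+\|\bar h\|_*\leq CR^2$. Both terms of \eqref{eq:B} are thus $O(zR^2S)$, and $zR^2=\eta^6$.

For (i), we note that
\begin{equation}\label{eq:hbounds}
\|\bar h\|_1\leq C\kappa^{-2}[\gamma],\qquad\|h^\circ\|_1\leq C\mu^{-1}[\gamma],\qquad\|\nabla h^\circ\|_1\prec[\gamma].
\end{equation}
The second bound follows by moving the divergence in $\gamma^\circ=\nabla\cdot p$ onto $Y_\mu$. For the third, split $\nabla Y_\mu$ smoothly at $|x|=1$. The inner part has $L^1$ norm $O(1)$, and the gradient of the outer part has $L^1$ norm $O(\log(1/\mu))$.

Since $\ip{h^\circ}{q_c}=-\ip{\nabla h^\circ}{p_c}$, we may replace $h$ by $\bar h$ in \eqref{eq:B} with an error $O_\prec(z[\gamma]S)$. By \eqref{eq:gauss} and \eqref{eq:dress}, we may then replace $\M_\kappa$ by $\I$ with an error $O_\prec(\kappa[\gamma]S)$. Now write
\[
F_g(q_c)=F_g(0)+\partial_{q_c}F_g(0)+\mathcal E(c).
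\]
By \eqref{eq:ideal}, the first term contributes zero. The second combines with the first term of \eqref{eq:B} to give the derivative of $F_g$ at $0$ in the static direction $\kappa^2(\bar h-\varpi*\bar h)/4\pi$. We have
\[
\|\bar h-\varpi*\bar h\|_1\leq\ell\|\nabla\bar h\|_1\prec\kappa^{-1}[\gamma],\qquad\|\bar h\|_2\leq C\kappa^{-1/2}[\gamma],
\]
so this derivative is $O_\prec(\kappa[\gamma]S)$.

It remains to bound the contribution of $\mathcal E$. With $q=q_c$,
\[
\mathcal E(c)=\bigl(F_g(q^R)-F_g(0)-\partial_{q^R}F_g(0)\bigr)+\bigl(F_g(q)-F_g(q^R)\bigr)-\partial_{q-q^R}F_g(0).
\]
The first bracket is $O_\prec(\eta^2S)$ by Cauchy's estimate. The other two terms are bounded by $CS'+CS|\ip g{\cC(q-q^R)}|$. By \eqref{eq:hbounds}, $\int\I(\dd c)|\ip{\bar h}{q_c}|\leq C[\gamma]$. Moreover, $|\ip{\bar h}{q_c}|\leq C[\gamma]$ for each $c$, so that \eqref{eq:newton} gives
\[
\int\I(\dd c)\,|\ip{\bar h}{q_c}|\,|\ip g{\cC(q_c-q_c^R)}|\leq C[\gamma]\,zR^2\|g\|_1\leq C\eta^5[\gamma].
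\]
Collecting these bounds proves (i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:series}]
Write $\widehat F(g)=\ee^{\ip g{\cC g}/2}F(g)$. For $h=\cC\gamma$ we have
\[
h=v*\Bigl(\gamma-\frac{\kappa^2}{4\pi}\bar h-\frac{\mu^2}{4\pi}h^\circ\Bigr).
\]
Apply \eqref{eq:ibp} in the direction given by the bracket, and divide by $\Xi(0)$. By \eqref{eq:cl1} and \eqref{eq:gauss}, the clusters excluded from $\M'$ contribute $O(z^{2J}\|h\|_1)$ when $\|g\|\leq C$. The other terms pass to the bulk limit by dominated convergence. By \eqref{eq:hbounds} and $\|Y_\mu\|_{L^{6/5}}+\|Y_\mu\|_{L^2}\leq C\mu^{-3/2}$, both $z^{2J}\|h\|_1$ and $\mu^2\|h^\circ\|$ are $O(\mu^{1/2}[\gamma])$. We bound the derivative in the direction $\mu^2h^\circ$ by Cauchy's estimate and multiply by $\ee^{\ip g{\cC g}/2}$. This gives, for $\|g\|\leq C$,
\begin{equation}\label{eq:SD}
\partial_\gamma\widehat W(g)=\mathcal B_\gamma\widehat W(g)+O(\mu^{1/2}[\gamma]).
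\end{equation}

The formal series satisfies a similar identity. If $\M'$ is restricted to a bounded region, then \eqref{eq:mayer} equals $\mathcal Z(g)/\mathcal Z(0)$, where
\[
\mathcal Z(g)=\sum_{n\geq0}\frac{t^n}{n!}\int\prod_{i=1}^n\M'(\dd c_i)\,\ee^{-\ip{g+q}{\cC_\lambda(g+q)}/2},\qquad q=\sum_iq_{c_i}.
\]
Differentiating, and then removing the restriction, we see that $\mathcal W_\lambda$ satisfies \eqref{eq:ibp} with $\cC_\lambda$ in place of $v*$ and $t\M'$ in place of $\M_\Lambda$. For $\lambda^2=(1-t)\kappa^2$ we have $h=\cC_\lambda(\gamma-t\kappa^2\bar h/4\pi)$. Comparing powers of $t$, we find
\[
\widehat W_0=1,\qquad\widehat W_j(0)=0,\qquad\partial_\gamma\widehat W_j=\mathcal B_\gamma\widehat W_{j-1}\quad(j\geq1).
\]
Hence the remainders $E_j=\widehat W-\sum_{i<j}\widehat W_i$ satisfy, for $j\geq1$,
\[
E_j(0)=0,\qquad\partial_\gamma E_j=\mathcal B_\gamma E_{j-1}+O(\mu^{1/2}[\gamma]).
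\]

We claim that $S_r(E_j)\prec\eta^j$ and $S_r'(E_j)\prec\eta^{j+2}$ for every fixed $r$ and all $j\leq J$. Note that $\mu^{1/2}\leq\eta^{J+2}$. For $j=0$ the claim follows from the bound on $W$, from \eqref{eq:SD} and from Lemma \ref{lem:gain} (ii). For $j\geq1$ we use $E_j(g)=\int_0^1\partial_gE_j(sg)\,\dd s$ and $[g]\leq r/\eta$. Lemma \ref{lem:gain} gives
\[
S_r(E_j)\prec\eta^{-1}\bigl(\eta^2S_{r'}(E_{j-1})+S'_{r'}(E_{j-1})+\mu^{1/2}\bigr),\qquad S_r'(E_j)\prec\eta^6S_{r'}(E_{j-1})+\mu^{1/2}.
\]
The claim follows by induction, and the proposition with it.
\end{proof}

\section{The van der Waals tail}\label{sec:tail}

This section is devoted to Theorem \ref{thm:tail}. All estimates are uniform in $\lambda$, and $y$ is as in the theorem.

\subsection{Power counting}
We decompose $b=b^\st+b^\dy$ into a \emph{static} and a \emph{dynamic} line, and we also introduce a \emph{contact} line:
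\[
b^\st(c,c')=\ip{\bar q_c}{Y_\lambda*\bar q_{c'}},\qquad b^\dy(c,c')=\ip{q_c^\circ}{Y_\mu*q_{c'}^\circ},\qquad b^\ct(c,c')=4\pi\ip{p_c}{p_{c'}}.
\]
The \emph{length} of a line is $s=1+|x(c)-x(c')|$. By \eqref{eq:pc}, for clusters of $\M'$,
\begin{equation}\label{eq:lines}
b^\st\prec s^{-1}\ee^{-\kappa s/2},\qquad b^\dy\prec s^{-3}\ee^{-\mu s/2},\qquad b^\ct\prec\mathbf 1_{s\leq C\ell}.
\end{equation}
Since $|b|\leq C$, we can write $\ee^{-b}-1=-b+b^2/2+b^3\vartheta(b)$ with $\vartheta(b)$ bounded. In this way each coefficient of \eqref{eq:Gamma} becomes a finite sum over connected multigraphs with static and dynamic lines and no self-loops. Triple lines carry an extra bounded factor that is invariant under Euclidean isometries.

For a connected multigraph $G$ with lines of the three types, let $\mathcal I(G)$ be its integral, with absolute values taken in all lines and measures. A \emph{bridge} of $G$ is a line whose removal disconnects $G$. A double line counts as a cycle.

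\begin{lemma}[Power counting]\label{lem:power}
For fixed $G$ the following bounds hold.
\begin{itemize}
\item[(i)] Suppose that $G$ has one root and no contact line. Then $\mathcal I(G)\prec z$. Unless $G$ is a tree of static lines, $\mathcal I(G)\prec z\kappa$. Unless $G$ has only static lines and at most one cycle, $\mathcal I(G)\prec z\kappa^2$.
\item[(ii)] Suppose that $G$ has two roots, with observables $N_\alpha(B)$ and $N_\beta(B+y)$, and that no dynamic line is a bridge. Then $\mathcal I(G)\prec z^2|y|^{-6}$. Unless $G$ has exactly one cycle, exactly two dynamic lines and no contact line, $\mathcal I(G)\prec\kappa z^2|y|^{-6}$.
\end{itemize}
Restricting any vertex to $|c|\geq2$ gains a further factor $z$.
\end{lemma}

\begin{proof}
Each root has total weight $O_\prec(z)$, so we fix the roots and integrate over the $n$ free vertices. Let $s_*=\ell^2/\kappa$. Up to a negligible error, static lines are shorter than $s_*$ and dynamic lines are shorter than $\ell^2/\mu$. Give such a line the scale $j\geq0$ if its length lies in $[2^j,2^{j+1})$, and give contact lines the scale $0$. There are $O_\prec(1)$ assignments of scales, and we fix one.

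Let $G_j$ consist of all vertices and of the lines of scale at most $j$. Let $f_j$ be the number of components of $G_j$ without a root. Let $l_j$ be the number of lines of scale larger than $j$, and $d_j$ the number of dynamic ones among them. Adding a line lowers $f_j$ by at most one. Therefore $l_j-f_j$, like $d_j$, is nonincreasing in $j$, and hence nonnegative.

Identify the roots, and choose a spanning tree by Kruskal's algorithm, taking lines in order of increasing scale. This tree has $f_j$ lines of scale larger than $j$. The region of integration thus has volume $O_\prec(\prod_j2^{3f_j})$. By \eqref{eq:lines}, the product of the lines is $O_\prec(\prod_j2^{-l_j-2d_j})$. The weights of the free vertices give $z^n\prec s_*^{-2n}$, with a further factor $z$ for each vertex that is not a monomer. The integral is therefore $O_\prec(\prod_j2^{-w_j})$, where
\begin{equation}\label{eq:degree}
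w_j=\begin{cases}2(n-f_j)+(l_j-f_j)+2d_j&\text{if }2^j\leq s_*,\\ 3(l_j-f_j)&\text{if }2^j>s_*.\end{cases}
\end{equation}
In the second case we used $l_j=d_j$. Every term in \eqref{eq:degree} is nonnegative.

In case (i), suppose that $w_j\leq1$ for some $j$ with $2^j\leq s_*$. Then $f_j=n$, so $G_j$ has no lines. Consequently $G$ has $n+w_j$ lines, all static. This proves (i).

In case (ii), let $s_*<2^j\leq|y|/C$. Such $j$ exist, and for $C$ large the two roots lie in different components of $G_j$. Contracting the components of $G_j$ gives a connected multigraph with $f_j+2$ vertices. Its lines are dynamic, so it has no bridge. Hence $d_j=l_j\geq f_j+2$ and $w_j\geq6$. By monotonicity, $l_j-f_j\geq2$ and $d_j\geq2$ also when $2^j\leq s_*$. Thus $w_j\geq6$ whenever $2^j\leq|y|/C$, which gives the first bound.

If $w_j=6$ for some $j$ with $2^j\leq s_*$, then $f_j=n$ and $G_j$ has no lines. So $G$ has $n+2$ lines, exactly two of them dynamic, and no contact line. Otherwise $w_j\geq7$ for all these $j$, and we gain a factor $1/s_*\leq\kappa$.
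\end{proof}

\subsection{Proof of Theorem \ref{thm:tail}}
Take $J\geq60M+30$. The error in Corollary \ref{cor:graphs} is then $O(\kappa z^2|y|^{-6})$, and $\mu\leq\kappa|y|^{-6}$. It remains to evaluate each coefficient of $\Gamma_\lambda(N_\alpha(B),N_\beta(B+y))$.

\medskip\noindent\emph{Step 1: dynamic bridges.}
Suppose that one side of a dynamic bridge contains no root. Then the graph vanishes: we integrate over translations of that side and use $\int\dd x\,b^\dy(c,c'+x)=0$.

Suppose instead that the bridge separates the roots. Let $c$ be its endpoint on the side of the first root. Integrate $p_c$ over all vertices on that side, with their weights and lines. The result is a smooth integrable vector field $P(\tau,x)$. Since $B$ and $\chi$ are radial, $P(\tau,Ox)=OP(\tau,x)$ for every orthogonal matrix $O$. Hence $P$ is radial and curl-free, and
\[
-\nabla\bigl(\nabla\cdot(Y_\mu*P)\bigr)=-\Delta Y_\mu*P=4\pi P-\mu^2Y_\mu*P .
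\]
Without changing the value of the graph, we may therefore replace $b^\dy$ on this bridge by
\[
b^\ct(c,c')-\mu^2\ip{p_c}{Y_\mu*p_{c'}} .
\]
The new line is again invariant under isometries, so we can treat all dynamic bridges in turn.

The $\mu^2$-line is $O_\prec(\mu^2)$ pointwise, and its integral over $x(c')$ is $O_\prec(1)$. If a term contains such lines, we bound one of them pointwise and integrate its two sides along spanning trees from their roots. Each free vertex costs $O_\prec(z\kappa^{-2})=O_\prec(1)$, so the term is $O_\prec(z^2\mu^2)$. To all other terms we apply Lemma \ref{lem:power} (ii).

\medskip\noindent\emph{Step 2: the leading graphs.}
Up to an error $O_\prec(\kappa z^2|y|^{-6})$, we are left with graphs that have one cycle, two dynamic lines lying on it, and no contact line. By \eqref{eq:dress} we may also replace $\M_\lambda$ by $\I$ at every vertex.

By \eqref{eq:ideal}, such a graph vanishes if it has a free leaf. It also vanishes if it has a free vertex of degree two with one static and one dynamic line. If a path of static lines joins the roots, the graph is negligible. In the remaining graphs, each root is joined to the cycle by a static chain, possibly of length zero, and the two chains end at different vertices of the cycle. Each of the two arcs between these vertices contains one dynamic line, and hence consists of that line alone. The graph is thus made of two static chains, whose ends $c,c'$ are joined by the factor $\frac12b^\dy(c,c')^2$.

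\medskip\noindent\emph{Step 3: evaluation.}
For a monomer with path $x(\tau)$, let $\xi(\tau)=x(\tau)-\int_0^1x(\tau')\,\dd\tau'$. Outside a region with negligible contribution, $x(c')-x(c)=y+O(s_*)$. By \eqref{eq:pc}, if $c,c'$ have charges $e,e'$ and masses $m,m'$, then
\[
b^\dy(c,c')=-ee'\int_0^1\dd\tau\,\xi(\tau)\cdot\nabla^2v(y)\,\xi'(\tau)+O_\prec\Bigl(\frac1{|y|^3}\Bigl(\frac1{\kappa|y|}+\mu|y|\Bigr)\Bigr).
\]
We keep only the main term, which does not depend on the positions of $c$ and $c'$. Up to a negligible error from the conditioning, the components of $\xi$ are uncorrelated, each with covariance $m^{-1}\sum_{k\neq0}(2\pi k)^{-2}\ee^{2\pi\mathrm ik(\tau-\tau')}$. We have $\sum_{k\neq0}(2\pi k)^{-4}=1/720$ and $\tr\bigl((\nabla^2v(y))^2\bigr)=6|y|^{-6}$. Hence one half of the mean square of the main term is
\[
\frac1{240|y|^6}\,\frac{e^2}m\,\frac{e'^2}{m'} .
\]
Integrate the positions along each chain, starting from its far end. A static line between charges $e_1$ and $e_2$ gives $-4\pi e_1e_2/\lambda^2$, whatever the shapes of the loops. The number of labellings cancels the factor $1/n!$. Summing over the length $k$ of the chain, the side of the first root gives $z_\alpha\mathcal A_\alpha(t,\lambda)$, where
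\[
\mathcal A_\alpha(t,\lambda)=\frac{e_\alpha^2}{m_\alpha}+e_\alpha\sum_{k\geq1}\Bigl(-\frac{4\pi t}{\lambda^2}\Bigr)^k\Bigl(\frac{\kappa^2}{4\pi}\Bigr)^{k-1}\sum_{\alpha'}\frac{z_{\alpha'}e_{\alpha'}^3}{m_{\alpha'}}
=\frac{e_\alpha^2}{m_\alpha}-\frac{4\pi te_\alpha}{\lambda^2+t\kappa^2}\sum_{\alpha'}\frac{z_{\alpha'}e_{\alpha'}^3}{m_{\alpha'}} .
\]
We have shown that, coefficient by coefficient,
\[
\Gamma_\lambda\bigl(N_\alpha(B),N_\beta(B+y)\bigr)=\frac{z_\alpha z_\beta\,\mathcal A_\alpha(t,\lambda)\mathcal A_\beta(t,\lambda)}{240|y|^6}+O_\prec\Bigl(\frac{z^2}{|y|^6}\Bigl(\kappa+\frac1{\kappa|y|}\Bigr)\Bigr).
\]
For $\lambda^2=(1-t)\kappa^2$, the series $\mathcal A_\alpha(t,\lambda)$ becomes an affine function of $t$, with value $\mathcal A_\alpha$ at $t=1$. Applying $\mathcal R_J$ completes the proof. \qed

\section{The expansion of the pressure}\label{sec:pressure}

To prove Theorem \ref{thm:pressure}, we need to know how a single graph depends on $\kappa$. We say that a function has a \emph{power-log expansion} if, as $\kappa\to0$, it has an asymptotic expansion $\sum_{k\geq k_0}\kappa^kQ_k(\log\kappa)$ with integer $k$ and polynomials $Q_k$.

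\begin{lemma}\label{lem:powerlog}
Fix a connected graph $G$ on $\{0,\dots,n\}$ and an integer $k\geq0$. For clusters $c_0,\dots,c_n$ with $x(c_i)=0$ and $|c_i|\leq2J$, put $x_0=0$ and
\[
I(\lambda,\mu)=\int\dd x_1\cdots\dd x_n\prod_{i=0}^n\ee^{-b(c_i,c_i)/2}\prod_{\{i,j\}\in G}\bigl(\ee^{-b(c_i+x_i,c_j+x_j)}-1\bigr).
\]
Then $(\lambda\partial_\lambda)^kI$, evaluated at $(\lambda,\mu)=(\kappa,\kappa^J)$, has a power-log expansion. Its coefficients, and the constants in its remainder estimates for $\kappa<1/2$, are bounded by polynomials in $d=\max_id(c_i)$.
\end{lemma}

The proof is in Appendix \ref{app:powerlog}.

\begin{proof}[Proof of Theorem \ref{thm:pressure}]
Let $N(B)=\sum_\alpha N_\alpha(B)$. By \eqref{eq:one}, \eqref{eq:cl1} and Proposition \ref{prop:apriori}, we have $\langle N(B+x)\rangle_L\leq Cz$ for all $x$, so the layer near the wall can be ignored. Corollary \ref{cor:graphs} then gives
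\begin{equation}\label{eq:density}
\rho(z)=\mathcal R_J\Gamma_\lambda(N(B))+O_\prec(\eta^J).
\end{equation}
By translation invariance, the main term is a finite sum of functions from Lemma \ref{lem:powerlog}. Each is multiplied by a constant and an integer power of $z$, and integrated over the shapes $c_i$. The measures on shapes depend on $z$ only through the restriction $d(c_i)\leq\ell$.

Integrating along a spanning tree shows that $(\lambda\partial_\lambda)^kI=O(\mu^{-2n})$, uniformly in the shapes. By \eqref{eq:gauss}, we may therefore drop the restriction with a negligible error, and then integrate the expansion of Lemma \ref{lem:powerlog} term by term. Since $z$ is a constant multiple of $\kappa^2$, the main term of \eqref{eq:density} has a power-log expansion. As $J$ is arbitrary and such expansions are unique, $\rho$ has one too, and it is the same for all limit points.

We now identify its first terms. By Lemma \ref{lem:power} (i), up to an error $O_\prec(z^2)$ we need only consider graphs of monomers with static lines and at most one cycle. The root is summed over all species, so by translation invariance it has the same weight as any other vertex.

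The integral of a tree factorizes over its vertices. By \eqref{eq:dress} and $\sum_\alpha z_\alpha e_\alpha=0$, each leaf gains a factor $\kappa$. Trees with at least two vertices are therefore $O_\prec(z^2)$. In a graph with one cycle we may replace $\M_\lambda$ by $\I$, after which it vanishes if it has a leaf. What remains is the single vertex, which gives $\sum_\alpha z_\alpha+\kappa^2\lambda/8\pi+O_\prec(z^2)$, and the rings. By \eqref{eq:ideal}, the rings give
\[
\frac12\sum_{k\geq2}t^{k-1}\int\frac{\dd\theta}{(2\pi)^3}\Bigl(\frac{-\kappa^2\,\widehat\varpi(\theta)}{|\theta|^2+\lambda^2}\Bigr)^k,
\]
where the Fourier transform of $\varpi$ satisfies $\widehat\varpi(\theta)=1+O_\prec(\min(1,|\theta|^2))$. Replacing $\widehat\varpi$ by $1$ costs $O_\prec(\kappa^4)$ in each coefficient, and the series becomes $\kappa^2(\sqrt{\lambda^2+t\kappa^2}-\lambda)/8\pi$. We add the single vertex and apply $\mathcal R_J$, to obtain
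\[
\rho(z)=\sum_\alpha z_\alpha+\frac{\kappa^3}{8\pi}+O_\prec(z^2).
\]

Finally, $\log\Xi$ is nonnegative and convex in $\log z$, and it is at most $Cz|\Lambda|$ by \eqref{eq:crude}. Hence $z\partial_z\log\Xi=\langle N\rangle_L\leq Cz|\Lambda|$ for every $L$. By Fatou's lemma, the estimate for the upper limit of the error in each truncation of the density expansion can be integrated against $\dd z/z$ from $0$. This gives \eqref{eq:pexp}.
\end{proof}

\appendix

\section{Proofs of the lemmas in Section \ref{sec:loops}}\label{app:aux}

\begin{proof}[Proof of Lemma \ref{lem:stab}]
We reduce the claim to stability of matter with a Yukawa interaction. This is known \cite{CLY1}, but we include a short derivation.

For a negative particle $i$, let $\delta_i$ be its distance to the nearest positive particle. Baxter's inequality \cite[Chapter 5]{LS} states that the Coulomb energy of charges $\pm1$ is at least $-3\sum_i\delta_i^{-1}$, where the sum is over the negative particles. The energy is affine in each charge, and deleting particles can only improve this bound. So the bound holds for our charges, with $C$ in place of $3$.

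Now $\ee^{-a|x-x'|}$ is the probability that $x$ and $x'$ lie in the same cell of an isotropic Poisson process of planes with suitable intensity. Applying the bound in each cell and averaging, we get $\sum_{i<j}e_ie_jY_a(x_i-x_j)\geq-C\sum_i\delta_i^{-1}$.

For $a$ large, the Fourier transform of $\chi$ satisfies $\widehat\chi(\theta)^2\leq a^2/(|\theta|^2+a^2)$ for all $\theta$. Then $u-Y_a$ has a nonnegative integrable Fourier transform, and so $U\geq-C\sum_i\delta_i^{-1}-CN$. Fix the positive particles, and let $\delta(x)$ be the distance from $x$ to them. Then $\int(\delta^{-1}-1)_+^{5/2}\leq CN$. The Lieb--Thirring inequality \cite[Chapter 4]{LS}, applied to each negative species, yields $T+sU\geq T/2-CN$ for $s\in[0,2]$. The lemma follows by comparison with the free gas, since the Dirichlet heat kernel is bounded by the free one.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:holder}]
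Rotate time so that $A$ is inserted at $\tau=0$. Include the real singular part of $V$ in $T$, and call the resulting operator $h$. By dominated convergence in the Feynman--Kac formula, we may truncate the imaginary singular part. So we assume that the remaining $V$ is bounded and uniformly continuous.

Replace its time integral by a Riemann sum, and let $V_j=V(j/n)$. We obtain the trace of the product of the $n$ operators $\ee^{-h/2n}\ee^{-V_j/n}\ee^{-h/2n}$, with $A$ inserted in the middle of the first. Apart from one factor $\|A\|_\infty$, their Schatten $n$-norms are at most
\[
\|\ee^{-h/2n}\ee^{-\re V_j/2n}\|_{2n}^2=\bigl(\tr(\ee^{-\re V_j/n}\ee^{-h/n})^n\bigr)^{1/n}.
\]
By the Feynman--Kac formula, $\tr(\ee^{-\re V(\tau)/n}\ee^{-h/n})^n\to\tr\ee^{-h-\re V(\tau)}$ uniformly in $\tau$. Apply H\"older's inequality for Schatten norms and let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:brown}]
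The law of either half of a bridge is bounded by a constant times Wiener measure. By the Cauchy--Schwarz inequality, it suffices to prove \eqref{eq:sausage} for Brownian motion on $[0,k]$. Let $\tau_1,\tau_2,\dots$ be the independent waiting times between successive displacements by a unit distance, and let $n$ count the displacements completed by time $k$. Then $|X(\omega)|\leq C(n+1)$ and $\mathbb P(n\geq j)\leq\ee^{sk}(\mathbb E\,\ee^{-s\tau_1})^j$. Since $\mathbb E\,\ee^{-s\tau_1}\to0$ as $s\to\infty$, this proves \eqref{eq:sausage}.

For \eqref{eq:gauss}, condition on the positions at integer times. The $N$ particle paths are then independent bridges. The interaction factor in $\M$ is bounded by $C\exp(C\sum_{i<j}\int_0^1|x_i-x_j|^{-1}\dd\tau)$. By Khas'minskii's lemma \cite{Simon}, all its moments are bounded uniformly in the endpoints. Moreover, the factor vanishes unless the unit neighbourhoods of the loops have a connected union. In that case $d(c)$ is at most $C$ plus the sum of the diameters of the loops. These diameters have Gaussian tails, and \eqref{eq:gauss} follows from the Cauchy--Schwarz inequality.
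\end{proof}

\section{Proof of Lemma \ref{lem:powerlog}}\label{app:powerlog}

We use a smooth version of Hepp's sectors \cite{Hepp}. We set $\lambda=\kappa$, and at first treat $\kappa$ and $\mu/\kappa$ as independent variables in $(0,1/2)$.

\medskip\noindent\emph{A single line.}
We have $b(c_i+x,c_j)=(\sigma*Y_\kappa+\sigma'*Y_\mu)(x)$, where $\sigma,\sigma'$ are smooth and supported in $\{|\xi|\leq Cd\}$. Their $L^1$ norms and derivatives are bounded uniformly in the shapes. The function $\sigma*Y_a(x)$ is smooth, up to the boundary, in each of the following coordinate systems, where $\hat x=x/|x|$:
\begin{itemize}
\item[(1)] $(x,a)$, for $|x|\leq C$;
\item[(2)] $(1/|x|,\,a|x|,\,\hat x)$, for $1/C\leq|x|\leq C/a$;
\item[(3)] $(a,\,1/(a|x|),\,\hat x)$, for $|x|\geq1/(Ca)$, where it vanishes to infinite order at $1/(a|x|)=0$.
\end{itemize}
In each case the derivatives are bounded by powers of $d$. For $|x|\leq2Cd$ this follows by putting the $x$-derivatives on $\sigma$. For $|x|\geq2Cd$ it follows from
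\[
Y_a(x-\xi)=\frac1{|x|}\,\frac{\exp\bigl(-a|x|\,\bigl|\hat x-\xi/|x|\bigr|\bigr)}{\bigl|\hat x-\xi/|x|\bigr|}.
\]
The same statements hold for $(a\partial_a)^k(\sigma*Y_a)$.

\medskip\noindent\emph{Sectors.}
Consider the lengths $|x_i-x_j|$ of the edges of $G$, together with the three lengths $1$, $1/\kappa$, $1/\mu$. Let $\theta\geq0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For each ordering of the lengths, take the product of $\theta(l/l')$ over all pairs in which $l$ precedes $l'$. The sum of these products is at least one. Dividing by it, we get a partition of unity. Fix one ordering; it contributes only if $1,1/\kappa,1/\mu$ occur in this order.

Kruskal's algorithm, applied in the chosen order, gives a spanning tree of $G$. We use its edge vectors $y_1,\dots,y_n$ as integration variables. List the $|y_i|$ and $1,1/\kappa,1/\mu$ in the chosen order as $r_0,\dots,r_{n+2}$. As coordinates we take the ratios $t_j=r_{j-1}/r_j\leq2$ and the directions $\hat y_i$.

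Any other edge vector is a signed sum of earlier tree vectors. If $r_j$ is the length of the last of these, the edge vector equals $r_j$ times a polynomial in the coordinates. On the support of the cutoff, this polynomial has modulus at least $1/2$. Hence every length is some $r_j$ times a smooth positive function, and every direction is smooth.

Since $\theta$ is constant near $0$ and near $\infty$, the cutoff is smooth and compactly supported on $[0,\infty)^{n+2}\times(S^2)^n$. By (1)--(3), the integrand is smooth on its support. If $r_{n+2}$ is the length of a tree edge, then by (3) the factor of that edge vanishes to infinite order at $1/(\mu r_{n+2})=0$.

\medskip\noindent\emph{The Mellin transform.}
The lengths $1,1/\kappa,1/\mu$ divide the $t_j$ into four consecutive blocks. The product of the second block is $\kappa$, and that of the third is $\mu/\kappa$. The volume element is
\[
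\mu^{-3n}\prod_{i=1}^n(\mu|y_i|)^3\,\frac{\dd|y_i|}{|y_i|}\,\dd\hat y_i .
\]
The monomial $\prod_i(\mu|y_i|)^3$ has positive exponents in the first block, and nonnegative exponents in the second and third. Its negative exponents in the fourth block are compensated by the vanishing to infinite order. We can therefore integrate out the directions and the first and fourth blocks. This leaves a smooth compactly supported function $F(t,t')$ of the two middle blocks, on a closed orthant, with derivatives bounded by powers of $d$.

Multiply the contribution of the sector by $\mu^{3n}$. Its Mellin transform in $(\kappa,\mu/\kappa)$ is then
\[
\int F(t,t')\prod_jt_j^{s-1}\dd t_j\prod_j(t_j')^{s'-1}\dd t_j' .
\]
By integration by parts, this function is meromorphic. It has poles, of bounded order, only where $s$ or $s'$ is a nonpositive integer, and it decays rapidly in the imaginary directions. We invert the transform and shift both contours to the left. The residues are integer powers of $\kappa$ and $\mu/\kappa$, multiplied by polynomials in their logarithms. The residues and the remainders are bounded in terms of finitely many derivatives of $F$. Setting $\mu/\kappa=\kappa^{J-1}$ and summing over the orderings proves the lemma. \qed

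\begin{thebibliography}{99}\small
\bibitem{ACP} A. Alastuey, F. Cornu and A. Perez, \emph{Virial expansions for quantum plasmas: diagrammatic resummations}, Phys. Rev. E \textbf{49} (1994), 1077.
\bibitem{AM} A. Alastuey and Ph. A. Martin, \emph{Absence of exponential clustering in quantum Coulomb fluids}, Phys. Rev. A \textbf{40} (1989), 6485.
\bibitem{AP} A. Alastuey and A. Perez, \emph{Virial expansion of the equation of state of a quantum plasma}, Europhys. Lett. \textbf{20} (1992), 19.
\bibitem{BL} J. Boursier and T. Lebl\'e, \emph{Existence of a fluid phase for the two-dimensional one-component plasma}, arXiv:2611.17174.
\bibitem{BFLLS} J. Bricmont, J.-R. Fontaine, J. L. Lebowitz, E. H. Lieb and T. Spencer, \emph{Lattice systems with a continuous symmetry I}, Commun. Math. Phys. \textbf{78} (1980), 281.
\bibitem{BY} L. S. Brown and L. G. Yaffe, \emph{Effective field theory for highly ionized plasmas}, Phys. Rep. \textbf{340} (2001), 1; arXiv:physics/9911055.
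\bibitem{BF} D. C. Brydges and P. Federbush, \emph{Debye screening}, Commun. Math. Phys. \textbf{73} (1980), 197.
\bibitem{BF2} D. C. Brydges and P. Federbush, \emph{Debye screening in classical Coulomb systems}, in: Rigorous Atomic and Molecular Physics, Plenum, 1981.
\bibitem{BK} D. C. Brydges and G. Keller, \emph{Absence of Debye screening in the quantum Coulomb system}, J. Stat. Phys. \textbf{76} (1994), 285.
\bibitem{BM} D. C. Brydges and Ph. A. Martin, \emph{Coulomb systems at low density: a review}, J. Stat. Phys. \textbf{96} (1999), 1163; arXiv:cond-mat/9904122.
\bibitem{BS} D. C. Brydges and E. Seiler, \emph{Absence of screening in certain lattice gauge and plasma models}, J. Stat. Phys. \textbf{42} (1986), 405.
\bibitem{CLY1} J. G. Conlon, E. H. Lieb and H.-T. Yau, \emph{The $N^{7/5}$ law for charged bosons}, Commun. Math. Phys. \textbf{116} (1988), 417.
\bibitem{CLY2} J. G. Conlon, E. H. Lieb and H.-T. Yau, \emph{The Coulomb gas at low temperature and low density}, Commun. Math. Phys. \textbf{125} (1989), 153.
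\bibitem{Cornu} F. Cornu, \emph{Exact algebraic tails of static correlations in quantum plasmas at low density}, Phys. Rev. Lett. \textbf{78} (1997), 1464.
\bibitem{Ebeling} W. Ebeling, \emph{Statistische Thermodynamik der gebundenen Zust\"ande in Plasmen}, Ann. Physik \textbf{19} (1967), 104.
\bibitem{Fefferman} C. Fefferman, \emph{The atomic and molecular nature of matter}, Rev. Mat. Iberoam. \textbf{1} (1985), 1.
\bibitem{FKSS} J. Fr\"ohlich, A. Knowles, B. Schlein and V. Sohinger, \emph{Interacting loop ensembles and Bose gases}, arXiv:2012.05110.
\bibitem{FP} J. Fr\"ohlich and Y. M. Park, \emph{Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems}, Commun. Math. Phys. \textbf{59} (1978), 235.
\bibitem{Ginibre} J. Ginibre, \emph{Some applications of functional integration in statistical mechanics}, in: Statistical Mechanics and Quantum Field Theory (Les Houches 1970), Gordon and Breach, 1971.
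\bibitem{GS} G. M. Graf and D. Schenker, \emph{On the molecular limit of Coulomb gases}, Commun. Math. Phys. \textbf{174} (1995), 215.
\bibitem{Hepp} K. Hepp, \emph{Proof of the Bogoliubov--Parasiuk theorem on renormalization}, Commun. Math. Phys. \textbf{2} (1966), 301.
\bibitem{Imbrie} J. Z. Imbrie, \emph{Debye screening for jellium and other Coulomb systems}, Commun. Math. Phys. \textbf{87} (1983), 515.
\bibitem{KPP} F. Karsch, A. Patk\'os and P. Petreczky, \emph{Screened perturbation theory}, Phys. Lett. B \textbf{401} (1997), 69.
\bibitem{Kennedy} T. Kennedy, \emph{Debye--H\"uckel theory for charge symmetric Coulomb systems}, Commun. Math. Phys. \textbf{92} (1983), 269.
\bibitem{KP} R. Koteck\'y and D. Preiss, \emph{Cluster expansion for abstract polymer models}, Commun. Math. Phys. \textbf{103} (1986), 491.
\bibitem{LP} J. L. Lebowitz and R. E. Pe\~na, \emph{Low density form of the free energy for real matter}, J. Chem. Phys. \textbf{59} (1973), 1362.
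\bibitem{LL} E. H. Lieb and J. L. Lebowitz, \emph{The constitution of matter: existence of thermodynamics for systems composed of electrons and nuclei}, Adv. Math. \textbf{9} (1972), 316.
\bibitem{LS} E. H. Lieb and R. Seiringer, \emph{The Stability of Matter in Quantum Mechanics}, Cambridge University Press, 2010.
\bibitem{RLER} G. R\"opke, C. Lin, W. Ebeling and H. Reinholz, \emph{The virial expansion of the Hydrogen equation of state in comparison to PIMC simulations: the quasiparticle concept, IPD, and ionization degree}, arXiv:2604.21425.
\bibitem{Simon} B. Simon, \emph{Schr\"odinger semigroups}, Bull. Amer. Math. Soc. \textbf{7} (1982), 447.
\end{thebibliography}

\end{document}
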